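\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{dt}[thm]{Definition}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{Generic Metrics and the\\ Seiberg-Witten Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

By a theorem of Freed and Uhlenbeck [7], the irreducible ${\rm SU}(2)$-instantons of positive charge on a 4-manifold are cut out transversally when the Riemannian metric is generic. In Seiberg-Witten theory one obtains transversality differently, by adding a generic 2-form to the equations [12], [20].

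Whether a generic metric alone is enough has, to our knowledge, remained open. The statement appears in work of Eichhorn and Friedrich [5]. Scala found that argument incomplete, and proved transversality for suitable metrics close to a K\"ahler metric [17]. For the linear Dirac equation there are results of Maier [14] and of Ammann, Dahl and Humbert [1]. The question matters in Riemannian geometry, where one works with {\sl monopole classes} [11], [10]. These are defined by the unperturbed equations, so the usual transversality theorem says nothing about them.

We have three aims:\\
- to prove the generic metrics theorem for the Seiberg-Witten equations on every closed oriented 4-manifold\\
- to show that it suffices to vary the metric in an arbitrarily small open set, keeping the volume form, or a compatible symplectic form, fixed\\
- to deduce that a non-torsion monopole class has non-negative expected dimension, and to list these classes for surfaces of general type with $p_g>0$.

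The known approach is to show that a certain tensor, built from a solution and an element of its obstruction space, cannot vanish. We do not prove this. We differentiate the tensor along rapidly oscillating changes of the metric, and find that its vanishing is a condition of infinite codimension. Arguments of this kind were used by Henry for boundary value problems [9]; a related idea is Wendl's treatment of Petri's condition for holomorphic curves [19].

\section{The equations and their dependence on the metric}

Let $X$ be a closed, connected, oriented 4-manifold with Euler characteristic $e$ and signature $\sigma$. Given a metric $g$ and a ${\rm Spin}^c$-structure, we write $S^\pm$ for the spinor bundles and $c$ for the Chern class of $\det S^+$. Clifford multiplication by a tangent vector is skew-Hermitian, and $v\cdot v=-|v|^2$. A unitary connection $A$ in $\det S^+$ determines a connection $\nabla$ in $S^\pm$ and a Dirac operator $D_A$.

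We fix a smooth real 2-form $\eta$ once and for all. The main case is $\eta=0$. The equations for $A$ and a section $\Phi$ of $S^+$ are
$$D_A\Phi=0\ ,\qquad (F_A+i\eta)^+=q(\Phi)\ ,\eqno(SW_\eta)$$
where $q(\Phi)$ is the imaginary self-dual form which acts as the trace-free part of $\Phi\otimes\Phi^*$. A solution is {\sl irreducible} if $\Phi\not\equiv0$.

\begin{dt}
A solution is regular if the linearization
$$\cD(a,\varphi)=\big(D_A\varphi+\tfrac12a\cdot\Phi\ ,\ d^+a-dq_\Phi(\varphi)\big)$$
is surjective.
\end{dt}

Near a regular irreducible solution, the moduli space is a manifold of dimension $\frac14(c^2-2e-3\sigma)$ [15]. The cokernel of $\cD$ is the kernel of its formal adjoint. It consists of the pairs $(\chi,\theta)$, with $\chi$ a section of $S^-$ and $\theta$ an imaginary self-dual form, which satisfy
$$D_A\chi-\kappa\,\theta\cdot\Phi=0\ ,\qquad d^*\theta+\beta(\Phi,\chi)=0\ .\eqno(1)$$
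Here $\kappa\neq0$ is a constant, and $\beta$ is a pointwise real-bilinear map whose form we do not need.

We shall allow metrics and fields in the Sobolev class $H^m$, with $m\geq6$. They are then of class $C^3$.

\begin{lm}
Let $(A,\Phi)$ be an irreducible solution, and let $(\chi,\theta)\neq0$ solve $(1)$. Then $\Phi$ and $\chi$ are both non-zero on a dense open set.
\end{lm}
\pf Apply $D_A$ to the first equation in (1) and $d^+$ to the second. By the Weitzenb\"ock formulae, $u=(\chi,\theta)$ satisfies
$|\nabla^*\nabla u|\leq C(|u|+|\nabla u|)$. So does $u=\Phi$. By Aronszajn's theorem [2], neither vanishes on a non-empty open set.

If the assertion failed, there would therefore be a non-empty open set on which $\chi=0$ and $\Phi$ has no zeros. There (1) gives $\theta\cdot\Phi=0$. A non-zero imaginary self-dual form acts invertibly on $S^+$, so $\theta$ vanishes on this set as well, a contradiction.
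\qed

Let $h$ be a trace-free $g$-symmetric endomorphism of $TX$, and put $g_h=g(e^{2h}\cdot,\cdot)$. The map $e^{-h}$ is an isometry from $(TX,g)$ to $(TX,g_h)$. Using it, we identify the spinor bundles, the Clifford multiplications and the self-dual forms of the two metrics. We call this the {\sl trivialization centred at $g$}. Symmetric endomorphisms will also be regarded as bilinear forms.

\begin{lm} {\rm [3]}
In the trivialization centred at $g$, the derivatives of $\nabla$ and $D_A$ at $h=0$, in a trace-free direction $k$, are
\begin{align*}
\dot\nabla_v&=\tfrac14\sum_{a,b}\big((\nabla_{e_a}k)(v,e_b)-(\nabla_{e_b}k)(v,e_a)\big)\,e_a\cdot e_b\cdot\ ,\\
\dot D_A&=-\sum_ae_a\cdot\nabla_{ke_a}-\tfrac12(\dv k)\cdot\ .
\end{align*}
Here $(e_a)$ is an orthonormal frame and $\dv k=\sum_a(\nabla_{e_a}k)e_a$.
\end{lm}

The curvature equation involves no derivatives of the metric. Let $\dot{SW}(k)$ be the derivative of $(D_A\Phi,\,(F_A+i\eta)^+-q(\Phi))$ in the direction $k$. Integrating the term with $\dv k$ by parts, we get:

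\begin{co}
One has $\re\langle\dot{SW}(k),(\chi,\theta)\rangle_{L^2}=-\frac12\int_X\langle k,\Pi\rangle$, where $\Pi$ is the symmetric part of
$$(u,v)\longmapsto\re\langle u\cdot\nabla_v\Phi,\chi\rangle-\re\langle u\cdot\Phi,\nabla_v\chi\rangle+R(u,v)\ ,\eqno(2)$$
and $R$ is a pointwise bilinear expression in $F_A+i\eta$ and $\theta$.
\end{co}

Fix a smooth metric $g_0$ and a non-empty open set $U\subset X$. We treat two spaces $\cR$ of smooth metrics at the same time.

\medskip\noindent
{\bf Case I.} $\cR$ consists of the metrics which equal $g_0$ outside $U$ and have the same volume form as $g_0$. We let $\cS_g$ be the bundle of trace-free $g$-symmetric endomorphisms.

\medskip\noindent
{\bf Case II.} The metric $g_0$ is compatible with a non-degenerate 2-form $\omega$. Then $\cR$ consists of the $\omega$-compatible metrics $g=\omega(\cdot,J_g\cdot)$ which equal $g_0$ outside $U$. We let $\cS_g$ be the bundle of $g$-symmetric endomorphisms which anticommute with $J_g$. These are trace-free.

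\medskip
In both cases, $h\mapsto(g_0)_h$ identifies $\cR$ with the space of smooth sections of $\cS_{g_0}$ vanishing outside $U$. Let $\cR^m$ be the closure of this space in $H^m$. The tangent space of $\cR^m$ at $g$ contains every $H^m$-section of $\cS_g$ with compact support in $U$. For $h$ in $\cS_g$, the trivialization centred at $g$ identifies $\cS_{g_h}$ with $\cS_g$.

Near $g$, the trivializations centred at $g_0$ and at $g$ differ by bundle isomorphisms which depend smoothly and pointwise on the metric. All our expressions are equivariant under these isomorphisms. For local arguments at $g$ we may therefore use the trivialization centred at $g$.

\section{Oscillating variations of the metric}

Fix a ${\rm Spin}^c$-structure and a smooth connection $A_0$. Consider tuples
$$z=(g;A,\Phi,\chi,\theta,f)\ ,$$
where $g\in\cR^m$, $f$ is an imaginary function, and all fields are of class $H^m$. Put
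$$\cF(z)=\begin{pmatrix}D_A\Phi\\ (F_A+i\eta)^+-q(\Phi)\\ d^*_{g_0}(A-A_0)\\ D_A\chi-\kappa\,\theta\cdot\Phi\\ d^*\theta+df+\beta(\Phi,\chi)\end{pmatrix}.$$
This is a smooth map with values in $H^{m-1}$. The function $f$ is there only to make the system elliptic. Let
$$P(z)\in L^2(U,\cS_g)$$
be the orthogonal projection of $\Pi|_U$ to $\cS_g$. The map $P$ is smooth as well. We want to study the set
$$\cZ=\{z\ |\ \cF(z)=0,\ P(z)=0,\ f=0,\ \Phi\not\equiv0,\ (\chi,\theta)\neq0\}\ .$$

Fix $z\in\cZ$, and let $\cE$ be the derivative of $\cF$ at $z$ with respect to the fields. It is a first order elliptic operator. Its principal part is {\sl block diagonal}, with four elliptic blocks acting on $\dot\Phi$, $\dot A$, $\dot\chi$ and $(\dot\theta,\dot f)$ respectively.

Choose a finite dimensional space $W$ of smooth sections which is complementary to $\cE(H^1)$ in $L^2$, and let $p$ be the projection onto $W$ along $\cE(H^1)$. Let $Gs$ be the solution $w$ of $\cE w=s-ps$ which is $L^2$-orthogonal to $\ker\cE$. By elliptic regularity, $G$ is bounded from $L^2$ to $H^1$ and from $H^{m-1}$ to $H^m$. For a tangent vector $k$ to $\cR^m$ at $g$, define
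$$w(k)=-G\big(\partial_g\cF(k)\big)\ ,\qquad \Lambda(k)=dP_z\big(k,w(k)\big)\ .$$

\begin{pr}
The linear map $\Lambda$ has infinite rank.
\end{pr}
\pf We construct tangent vectors $k_\lambda$ such that, as $\lambda\to\infty$, $\Lambda(k_\lambda)$ tends to zero weakly in $L^2$ but not in norm. This is impossible in a finite dimensional subspace. There are three steps.

\medskip
1. {\sl Choice of $k_\lambda$.} Consider the 3-form
$$\tau(u,v,w)=\re\langle(u\wedge v\wedge w)\cdot\Phi,\chi\rangle\ ,$$
and write $\tau=\iota_V{\rm vol}_g$. By Lemma 1.2 there is a point $x\in U$ with $\Phi(x)\neq0$ and $\chi(x)\neq0$. A 3-vector acts on $S^+$ like its Hodge dual, up to sign. Moreover $v\mapsto v\cdot\Phi(x)$ is a real isomorphism $T_xX\to S^-_x$. Hence $V(x)\neq0$.

In Case II put $J=J_g$. In Case I let $J$ be any $g$-orthogonal almost complex structure of class $H^m$ near $x$. Choose a smooth function $t$ whose gradient $\xi$ satisfies $J\xi=V$ at $x$. Near $x$, take an orthonormal frame of class $H^m$ of the form
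$$e_0=\xi/|\xi|\ ,\quad e_1=Je_0\ ,\quad e_2\ ,\quad e_3=Je_2\ .$$
Then
$$\tau(\xi,e_2,e_3)\neq0\quad\hbox{at }x\ .\eqno(3)$$
Let $\rho$ be a smooth function with $\rho(x)=1$, compactly supported in $U$ and in the domain of the frame. Set
$$k=\rho\,(e_2\otimes e_2-e_3\otimes e_3)\ ,\qquad k_\lambda=\lambda^{-1}\sin(\lambda t)\,k\ .$$
These endomorphisms anticommute with $J$, so they are tangent to $\cR^m$ in both cases. We have, uniformly on $X$,
$$k_\lambda=O(\lambda^{-1}),\quad \nabla k_\lambda=\cos(\lambda t)\,dt\otimes k+O(\lambda^{-1}),\quad \dv k_\lambda=O(\lambda^{-1}).\eqno(4)$$
The last estimate holds because $k\xi=0$.

\medskip
2. {\sl The fields contribute nothing in the limit.} Put $s_\lambda=\partial_g\cF(k_\lambda)$. By Lemma 1.3 and (4), the first and the fourth component of $s_\lambda$ tend to zero uniformly. So does the second, which contains no derivative of $k_\lambda$. The third is zero. The fifth is a first order linear expression in $k_\lambda$ with continuous coefficients, so it tends to zero weakly in $L^2$.

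It follows that $ps_\lambda\to0$ in norm, and that
$$w(k_\lambda)=(\dot A,\dot\Phi,\dot\chi,\dot\theta,\dot f)$$
tends to zero weakly in $H^1$, hence strongly in $L^2$.

Now look at the first four components of the equation $\cE w(k_\lambda)=-s_\lambda+ps_\lambda$. The right hand sides tend to zero in $L^2$, and so do all terms of order zero on the left. The elliptic estimates for the first three blocks give
$$\dot A,\ \dot\Phi,\ \dot\chi\longrightarrow0\quad\hbox{in }H^1\ .$$
The tensor (2) contains at most first derivatives of $A$, $\Phi$ and $\chi$. It contains no derivative of $\theta$, and does not involve $f$. Therefore $dP_z(0,w(k_\lambda))\to0$ in $L^2$.

\medskip
3. {\sl The contribution of the metric.} Derivatives of the metric enter (2) only through the connection $\nabla$. Since $\xi$ is orthogonal to the image of $k$, Lemma 1.3 and (4) give
$$\dot\nabla_v=\tfrac12\cos(\lambda t)\,B_v+O(\lambda^{-1})\ ,\qquad B_v=(\xi\wedge kv)\cdot\ .$$
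The endomorphism $B_v$ is skew-Hermitian, and $u\cdot B_v+B_v\,u\cdot=2(u\wedge\xi\wedge kv)\cdot$ for every vector $u$. Up to $O(\lambda^{-1})$, the derivative of (2) in the direction $k_\lambda$ is thus
$$\tfrac12\cos(\lambda t)\,\re\big(\langle u\cdot B_v\Phi,\chi\rangle-\langle u\cdot\Phi,B_v\chi\rangle\big)=\cos(\lambda t)\,\tau(u,\xi,kv)\ .$$
Let $Q$ be the projection to $\cS_g$ of the symmetric part of $(u,v)\mapsto\tau(u,\xi,kv)$. Together with step 2, we have shown that
$$\Lambda(k_\lambda)-\cos(\lambda t)\,Q\longrightarrow0\quad\hbox{in }L^2\ .$$

The tensor $e_2\otimes e_3+e_3\otimes e_2$ anticommutes with $J$ and so belongs to $\cS_g$. Hence the projection does not change the $(e_2,e_3)$-component, and
$$Q(e_2,e_3)=\tfrac12\rho\,\big(\tau(e_2,\xi,-e_3)+\tau(e_3,\xi,e_2)\big)=\rho\,\tau(\xi,e_2,e_3)\ .$$
By (3), $Q\not\equiv0$. Since $dt\neq0$ on the support of $Q$, the Riemann-Lebesgue lemma shows that $\cos(\lambda t)Q$ tends to zero weakly, while its squared norm tends to $\frac12\|Q\|_{L^2}^2>0$.
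\qed

\begin{co}
The projection of $\cZ$ to $\cR^m$ is meagre.
\end{co}
\pf Let $z\in\cZ$ and $n=\dim\ker\cE$. By the implicit function theorem, the equation $(1-p)\cF=0$ defines a Hilbert manifold $Y$ near $z$. Its projection to $\cR^m$ is a submersion with $n$-dimensional fibres, and $T_zY$ contains all the vectors $(k,w(k))$.

By Proposition 2.1, there are continuous linear functionals $\ell_0,\dots,\ell_n$ such that the functions $\ell_i\circ P|_Y$ have independent differentials at $z$. Near $z$, their common zero set is a submanifold $Y'\subset Y$ of codimension $n+1$, and it contains a neighbourhood of $z$ in $\cZ$. The projection $Y'\to\cR^m$ is a smooth Fredholm map of index $-1$. Its image is meagre by the Sard-Smale theorem [18]. Our spaces are separable, so countably many of these neighbourhoods cover $\cZ$.
\qed

\section{The generic metrics theorem}

We call a metric {\sl $\eta$-regular} if, for every ${\rm Spin}^c$-structure, all irreducible solutions of $(SW_\eta)$ are regular.

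\begin{thm}
Let $X$ be a closed, connected, oriented 4-manifold, and let $\eta$ be any fixed smooth 2-form, for instance $\eta=0$. Let $g_0$ be a metric and $U\subset X$ a non-empty open set. The $\eta$-regular metrics form a residual subset, for the $C^\infty$-topology, of each of the following spaces:\\
1. the space of all metrics on $X$;\\
2. the space of metrics which equal $g_0$ outside $U$ and have the volume form of $g_0$;\\
3. the space of $\omega$-compatible metrics which equal $g_0$ outside $U$, if $g_0$ is compatible with a non-degenerate 2-form $\omega$.
\end{thm}
\pf There are only countably many ${\rm Spin}^c$-structures, so we may fix one. We begin with the spaces $\cR$ in 2.\ and 3., and work first in $\cR^m$.

Regard $(SW_\eta)$ as an equation for triples $(g,A,\Phi)$ with $g\in\cR^m$, $d^*_{g_0}(A-A_0)=0$ and $\Phi\not\equiv0$. Every irreducible solution can be put into this gauge. Infinitesimal gauge transformations lie in $\ker\cD$, so the gauge condition does not change the image of $\cD$.

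Suppose that at some solution the derivative with respect to all three variables is not surjective. Its image contains that of $\cD$. Hence it is $L^2$-orthogonal to a non-zero solution $(\chi,\theta)$ of (1), which is of class $H^m$. By Corollary 1.4, $\int_X\langle k,\Pi\rangle=0$ for all sections $k$ of $\cS_g$ with compact support in $U$. This means that $(g;A,\Phi,\chi,\theta,0)\in\cZ$. By Corollary 2.2, such metrics $g$ form a meagre set.

The solutions at which the full derivative is surjective form a separable Hilbert manifold, with a smooth Fredholm projection to $\cR^m$. The differential of this projection is onto exactly at the regular solutions. By the Sard-Smale theorem its critical values form a second meagre set. For $g$ outside both sets, all irreducible solutions are regular.

It remains to pass to smooth metrics. For $j\geq1$, let $\mathcal O_j$ be the set of $H^m$-metrics for which every solution with $\|\Phi\|_{L^2}\geq1/j$ is regular. This set is open. Indeed, suppose that $g_\nu\to g$ in $H^m$, and that each $g_\nu$ has a non-regular solution with $\|\Phi_\nu\|_{L^2}\geq1/j$. The estimates in the compactness theorem [12], [15] are uniform in $\nu$. After gauge transformations, a subsequence therefore converges in $C^1$ to a solution for $g$ with $\|\Phi\|_{L^2}\geq1/j$. The limit is not regular, because surjectivity of $\cD:H^1\to L^2$ is an open condition.

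Thus $\mathcal O_j\cap\cR^m$ is open and dense in $\cR^m$. Since $\cR$ is dense in $\cR^m$, the set $\mathcal O_j\cap\cR$ is dense in $\cR$ for the $H^m$-norm. It does not depend on $m$, so it is open and dense for the $C^\infty$-topology. Intersecting over $j$ proves 2.\ and 3. As $g_0$ was arbitrary, the smooth elements of $\mathcal O_j$ are also dense in the space of all smooth metrics, and 1.\ follows.
\qed

Part 3.\ applies, for example, to a symplectic form $\omega$ and the perturbation $\eta=r\omega$ with $r$ fixed: a generic compatible almost complex structure makes all irreducible solutions regular.

If $b^+(X)\geq1$ and $c$ is not a torsion class, the metrics for which the harmonic representative of $c$ is anti-self-dual form a closed set with empty interior ([4], Section 4.3). For all other metrics, $(SW_0)$ has no reducible solutions. This gives:

\begin{co}
Suppose that $b^+(X)\geq1$. For a generic metric, and for every ${\rm Spin}^c$-structure whose Chern class $c$ is not torsion, the moduli space of the unperturbed equations $(SW_0)$ is a closed manifold of dimension $\frac14(c^2-2e-3\sigma)$. It is empty if this number is negative.
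\end{co}

\section{Monopole classes}

\begin{dt} {\rm (cf.\ [11])}
A class $c\in H^2(X,\mathbb Z)$ is a monopole class if, for every metric, $(SW_0)$ has a solution in some ${\rm Spin}^c$-structure with Chern class $c$.
\end{dt}

The definition does not require the solutions to be detected by an invariant, or to survive a perturbation of the equations. A torsion Chern class is always a monopole class, because of the flat connections. For the other classes, Corollary 3.2 yields at once:

\begin{thm}
If $b^+(X)\geq1$, every non-torsion monopole class satisfies
$$c^2\geq2e+3\sigma\ .$$
\end{thm}

This removes the hypothesis on the expected dimension from LeBrun's inequalities [13].

\begin{co}
Suppose that $b^+(X)\geq1$ and that $X$ has a non-torsion monopole class. Then the scalar curvature $s$ of any metric on $X$ satisfies
$$\int_Xs^2\geq32\pi^2(2e+3\sigma)\ .$$
If $X$ admits an Einstein metric, then $e\geq3\sigma$.
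\end{co}
\pf (cf.\ [13]) A solution of $(SW_0)$ gives $\int_Xs^2\geq32\pi^2(c^+)^2$, where $c^+$ is the self-dual part of the harmonic representative of $c$. Since $(c^+)^2\geq c^2$, the first claim follows from Theorem 4.2. For an Einstein metric we conclude that
$$2e-3\sigma=\frac1{4\pi^2}\int_X\Big(\frac{s^2}{24}+2|W^-|^2\Big)\geq\frac13(2e+3\sigma)\ ,$$
which is the second claim.
\qed

On a K\"ahler surface the solutions are described by divisors. We write $K$ for the canonical class, and count the zero divisor as effective.

\begin{pr} {\rm [20], [16]}
Let $X$ be a compact K\"ahler surface with K\"ahler form $\omega$. Twist the canonical ${\rm Spin}^c$-structure by a line bundle $M$, so that $c=2c_1(M)-K$, and suppose that $(SW_0)$ has a solution. Then $c$ is of type $(1,1)$. If $c\cdot[\omega]<0$, then $c_1(M)$ is the class of an effective divisor. If $c\cdot[\omega]>0$, the same holds for $K-c_1(M)$.
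\end{pr}

With Theorem 4.2 available, the argument which determines the basic classes [8] applies to monopole classes too. (Only metrics near K\"ahler metrics matter here, so one could also start from [17].)

\begin{thm}
Let $X$ be the blow-up of a minimal surface $X_0$ of general type in $n\geq0$ distinct points, and assume $p_g>0$. Let $K_0$ be the pull-back of the canonical class of $X_0$, and let $E_1,\dots,E_n$ be the exceptional classes. The non-torsion monopole classes of $X$ are exactly the classes
$$\pm K_0\pm E_1\pm\dots\pm E_n\ .$$
\end{thm}
\pf The listed classes have Seiberg-Witten invariant $\pm1$ [20], [8], so they are monopole classes.

Conversely, let $c$ be a non-torsion monopole class. By Proposition 4.4 it has type $(1,1)$, and $|c\cdot[\omega]|\leq K\cdot[\omega]$ for every K\"ahler class $[\omega]$. Since $K_0$ is nef, it is a limit of K\"ahler classes, and therefore
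$$|c\cdot K_0|\leq K_0^2\ .$$
Write $c=c_0+\sum m_iE_i$, with $c_0$ pulled back from $X_0$. The $m_i$ are odd, because $c$ is characteristic. Theorem 4.2 reads $c^2\geq K_0^2-n$. Together with the Hodge index theorem, this gives
$$K_0^2+\sum_i(m_i^2-1)\ \leq\ c_0^2\ \leq\ \frac{(c_0\cdot K_0)^2}{K_0^2}\ \leq\ K_0^2\ .$$
Hence $m_i=\pm1$ for all $i$, and $c_0=\pm K_0$ modulo torsion.

Charge conjugation shows that $-c$ is a monopole class as well, so we may assume $c_0=-K_0$ modulo torsion. For a K\"ahler class close to $K_0$ we then have $c\cdot[\omega]<0$. Thus $c=2[C]-K$ with $C$ an effective divisor. The direct image of $C$ in $X_0$ is effective and numerically trivial, hence zero. So $C$ is supported on the exceptional curves, and $c_0=-K_0$ holds in integral cohomology.
\qed

Every surface of general type is diffeomorphic to such a blow-up of its minimal model. For $p_g>0$, its non-torsion monopole classes are therefore precisely its basic classes.

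\bigskip\noindent
{\bf Remark:} The proof of Proposition 2.1 uses that $\tau$ is non-zero wherever $\Phi$ and $\chi$ are. This is special to the equations with a single spinor and structure group ${\rm U}(1)$. We make no claim about non-abelian monopoles, for which transversality is known with additional parameters [6].

\bigskip
\begin{center}{\Large\bf Bibliography}\end{center}
\parindent0pt
\parskip3pt

1. Ammann, B., Dahl, M., Humbert, E.: {\it Harmonic spinors and local deformations of the metric}, Math. Res. Lett. 18, 927-936 (2011)

2. Aronszajn, N.: {\it A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36, 235-249 (1957)

3. Bourguignon, J.-P., Gauduchon, P.: {\it Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. 144, 581-599 (1992)

4. Donaldson, S. K., Kronheimer, P. B.: {\it The geometry of four-manifolds}, Oxford University Press (1990)

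5. Eichhorn, J., Friedrich, T.: {\it Seiberg-Witten theory}, Banach Center Publ. 39, 231-267 (1997)

6. Feehan, P. M. N.: {\it Generic metrics, irreducible rank-one PU(2) monopoles, and transversality}, Comm. Anal. Geom. 8, 905-967 (2000)

7. Freed, D. S., Uhlenbeck, K. K.: {\it Instantons and four-manifolds}, Springer (1984)

8. Friedman, R., Morgan, J. W.: {\it Algebraic surfaces and Seiberg-Witten invariants}, J. Algebraic Geom. 6, 445-479 (1997)

9. Henry, D.: {\it Perturbation of the boundary in boundary-value problems of partial differential equations}, London Math. Soc. Lecture Note Ser. 318 (2005)

10. Kotschick, D.: {\it Monopole classes and Einstein metrics}, Int. Math. Res. Not., 593-609 (2004)

11. Kronheimer, P. B.: {\it Minimal genus in $S^1\times M^3$}, Invent. Math. 135, 45-61 (1999)

12. Kronheimer, P. B., Mrowka, T. S.: {\it The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1, 797-808 (1994)

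13. LeBrun, C.: {\it Einstein metrics and Mostow rigidity}, Math. Res. Lett. 2, 1-8 (1995)

14. Maier, S.: {\it Generic metrics and connections on Spin- and Spin$^c$-manifolds}, Comm. Math. Phys. 188, 407-437 (1997)

15. Morgan, J. W.: {\it The Seiberg-Witten equations and applications to the topology of smooth four-manifolds}, Princeton University Press (1996)

16. Okonek, Ch., Teleman, A.: {\it Seiberg-Witten invariants and rationality of complex surfaces}, Math. Z. 225, 139-149 (1997)

17. Scala, L.: {\it Perturbations of the metric in Seiberg-Witten equations}, Ann. Inst. Fourier 61, 1259-1297 (2011)

18. Smale, S.: {\it An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87, 861-866 (1965)

19. Wendl, C.: {\it Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198, 93-230 (2023)

20. Witten, E.: {\it Monopoles and four-manifolds}, Math. Res. Lett. 1, 769-796 (1994)

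\end{document}
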